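\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gev}{\mathrm{Gev}^\sigma}
\newcommand{\lin}{{\mathrm{lin}}}
\newcommand{\ini}{{\mathrm{in}}}
\newcommand{\NN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title[Inviscid damping of a body in a perfect fluid]{Inviscid damping of a massive point vortex and of a rigid disc in a perfect fluid}
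\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A massive point vortex, or a rigid disc with circulation, gyrates forever in an irrotational planar perfect fluid. We prove that a background vorticity, however weak, can bring it to rest, although the coupled system is conservative and reversible.

We first show that spectrally stable circular flows around the body are nonlinearly asymptotically stable under Gevrey perturbations supported away from the body. The body converges at a stretched exponential rate to an explicit position, and the flow becomes circular again. We then treat weak backgrounds, for which the sign of the vorticity gradient at a single radius, determined by the mass, decides between asymptotic stability and nonlinear instability. The proofs use a Volterra system for the fluid and the body together, and an explicit Fourier weight.
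\end{abstract}

\maketitle

\section{Introduction}

This article is about the long-time behavior of the vortex-wave system with gyroscopic effects,
\begin{equation}\label{point}
\begin{cases}
\partial_t\omega+\operatorname{div}(u\omega)=0,\qquad u=K*\omega+\gamma K(x-h),\qquad K(x)=\dfrac{x^\perp}{2\pi|x|^2},\\
m\ddot h=\gamma\big(\dot h-(K*\omega)(t,h)\big)^\perp .
\end{cases}
\end{equation}
It describes a point $h(t)$ of mass $m>0$ and circulation $\gamma$ in a planar perfect fluid of vorticity $\omega$. We treat at the same time a homogeneous rigid disc of radius $a>0$, mass $m$ and center $h(t)$:
\begin{equation}\label{disc}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla P=0,\quad \operatorname{div}u=0&\text{for }|x-h|>a,\\
(u-\dot h)\cdot\mathbf n=0&\text{for }|x-h|=a,\\
m\ddot h=-\displaystyle\oint_{|x-h|=a}P\,\mathbf n .
\end{cases}
\end{equation}
Here $\mathbf n=(x-h)/a$, the velocity vanishes at infinity, $\omega=\operatorname{curl}u$, and $\gamma$ is the conserved circulation around the disc. The spin of the disc is constant and plays no role. We regard \eqref{point} as the case $a=0$, we assume $\gamma>0$, and we set $M=m+\pi a^2$.

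Glass, Lacave and Sueur \cite{GLS} obtained \eqref{point} by shrinking a rigid body of fixed mass. The system underlies the spray model of Moussa and Sueur \cite{MS}, and for $m=0$ it is the vortex-wave system of Marchioro and Pulvirenti \cite{MP}. Lacave and Miot \cite{LM} proved that it is globally well posed when the vorticity is initially constant near the point. They also showed that the point stays in a bounded region if $\omega\ge0$. For the global theory of \eqref{disc}, see \cite{GS,Su}.

These results do not say what the body eventually does. If $\omega=0$, then $\dot h$ rotates forever with frequency $\gamma/M$, since there is lift but no drag. In a viscous fluid the disc slows down \cite{EHL}, but \eqref{point} and \eqref{disc} have no dissipation. They do contain a resonance. The fluid at distance $r$ turns with frequency $\gamma/(2\pi r^2)$, which equals that of the body at the \emph{critical radius}
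\[
r_c=\sqrt{M/2\pi}.
\]
This circle lies in the fluid exactly when $m>\pi a^2$, that is, when the body is denser than the fluid. Kop'ev and Chernyshev \cite{KC} found that, for the linearized equations, the resonance destabilizes a disc surrounded by a decreasing vorticity; see also \cite{KCY}. We prove that with the opposite gradient it stops the body, for the full nonlinear equations.

For a fluid without a body, nonlinear inviscid damping was proved by Bedrossian and Masmoudi \cite{BM} near the Couette flow, and by Ionescu and Jia \cite{IJ2} and Masmoudi and Zhao \cite{MZ} near monotone shear flows. The work closest to ours is \cite{IJ1}, where Ionescu and Jia prove the asymptotic stability of a \emph{massless} point vortex with zero background vorticity. In that case $\dot h$ is a functional of $\omega$, and it decays because $\omega$ mixes. For $m>0$ the same statement is false, as the circular motions show. The body is an oscillator, and all its damping has to come from its interaction with the background.

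\subsection*{Main results}

We identify $\R^2$ with $\C$ and denote complex conjugation by a star. We work in the frame of the body, with $y=x-h(t)=re^{i\theta}$ and $\ell=\dot h$. We write $F_k$ for the angular Fourier coefficients of $F$, and $\av F$ for its angular mean. Let
\[
p(r)=r-\frac{a^2}r,\qquad G_k(r,r')=-\frac1{2|k|}\bigg[\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^{|k|}-\Big(\frac{a^2}{rr'}\Big)^{|k|}\bigg].
\]
In both systems $\omega$ is transported by $u-\ell=\Omega\,y^\perp+\nabla^\perp\psi$, where
\begin{equation}\label{BS}
\begin{aligned}
\Omega&=\frac1{r^2}\Big(\frac\gamma{2\pi}+\int_a^r\av\omega\,r'dr'\Big),\\
\psi&=\sum_{k\ne0}e^{ik\theta}\int_a^\infty G_k(r,r')\omega_k(r')\,r'dr'+p(r)\Im(\ell^*e^{i\theta}).
\end{aligned}
\end{equation}
Let $\Gamma=\gamma+\int\omega\,dy$, which is conserved, and $D[\omega]=\int p(r)e^{i\theta}\omega\,dy$. When $\Gamma\neq0$, conservation of the impulse (Appendix~\ref{app:impulse}) reduces the equation of the body to
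\begin{equation}\label{impulse}
M\dot\zeta=i\big(\Gamma\zeta+D[\omega]\big),\qquad \zeta=h-h_\infty,\qquad h_\infty=h^\ini+\frac{D[\omega^\ini]+iM\ell^\ini}\Gamma .
\end{equation}
The superscript ``in'' refers to the initial data.

Fix $\sigma\in(1/2,1)$. A function belongs to the Gevrey class $\Gev$ if its derivatives of order $j$ are locally bounded by $C^{j+1}j!^{1/\sigma}$.

\begin{definition}
A \emph{profile} is a radial function $\bar\omega\in\Gev$ which is constant on $(a,r_1]$ and zero on $[r_2,\infty)$ for some $a<r_1<r_2$, and whose angular velocity $\bar\Omega$, given by \eqref{BS}, satisfies $\bar\Omega'<0$ on $(a,\infty)$.
\end{definition}

A profile with the body at rest is a steady state, with total circulation $\bar\Gamma>0$. We look for linear perturbations with stream function $\psi(r)e^{ik(\theta-ct)}$ and displacement $\zeta^*=\zeta_0e^{-ict}$. This gives
\begin{equation}\label{rayleigh}
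\begin{gathered}
\psi=\mathcal T_{k,c}\psi-\frac c2\zeta_0\,p,\qquad \mathcal T_{k,c}\psi(r):=\int G_k(r,r')\frac{\bar\omega'(r')\psi(r')}{\bar\Omega(r')-c-i0}\,dr',\\
\zeta_0=0\ \text{ if }k\ge2,\qquad (Mc-\bar\Gamma)\zeta_0=2\pi\int\frac{p\,\bar\omega'\psi}{\bar\Omega-c-i0}\,dr\ \text{ if }k=1 .
\end{gathered}
\end{equation}

\begin{definition}
A profile is \emph{spectrally stable} if, for every $k\ge1$ and every $c$ with $\Im c\ge0$, the only solution $(\psi,\zeta_0)\in H^1_{\rm loc}\times\C$ of \eqref{rayleigh} is zero.
\end{definition}

\begin{theorem}\label{thm:main}
Let $a\ge0$ and let $\bar\omega$ be a spectrally stable profile. For all $L>0$ and $s\in(1/2,\sigma)$ there exist $\eps_0,C>0$ with the following property. Assume that $\omega^\ini-\bar\omega$ is supported in $\{r_1\le|y|\le r_2\}$ and that, for some $\eps\le\eps_0$,
\begin{equation}\label{data}
|\ell^\ini|\le\eps,\qquad \|\nabla^j(\omega^\ini-\bar\omega)\|_{L^\infty}\le\eps L^jj!^{1/\sigma}\quad\text{for all }j\ge0 .
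\end{equation}
Then the solution of \eqref{point} if $a=0$, or of \eqref{disc} if $a>0$, satisfies
\begin{equation}\label{stop}
|h(t)-h_\infty|+|\dot h(t)|\le C\eps\,e^{-t^s},\qquad t\ge0 .
\end{equation}
Moreover, there is a function $\Omega_\infty$ such that
\begin{equation}\label{damp}
\sup_{|y|>a}\big|u(t,h(t)+y)-\Omega_\infty(|y|)\,y^\perp\big|\le\frac{C\eps}{1+t},\qquad t\geq0.
\end{equation}
In particular the vorticity converges weakly to a function that is radial about $h_\infty$.
\end{theorem}

The profile need not be small. Since $r_1$ may be decreased and $r_2$ increased, the perturbation may have any compact support away from the body. To our knowledge, this is the first nonlinear asymptotic stability result for a body with inertia moving freely in a perfect fluid.

Our second result settles the stability of weak backgrounds whose gradient does not vanish at $r_c$.

\begin{theorem}\label{thm:dich}
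Assume $m>\pi a^2$, which is automatic for a point vortex. Let $w\in\Gev$ be radial, constant on $(a,r_1]$ and zero on $[r_2,\infty)$. For all sufficiently small $\kappa>0$, the function $\bar\omega=\kappa w$ is a profile, and the following holds.
\begin{enumerate}
\item[(i)] If $w'(r_c)>0$, then $\bar\omega$ is spectrally stable, so that Theorem~\ref{thm:main} applies.
\item[(ii)] If $w'(r_c)<0$, then $\bar\omega$ is nonlinearly unstable. There exist $L,\eps_1>0$ such that, for every $\eps>0$, some data satisfying the support condition and \eqref{data} give $\sup_{t\ge0}|\dot h(t)|\ge\eps_1$.
\end{enumerate}
\end{theorem}

\begin{remark*}
A weak monotone vortex whose sign is opposite to that of $\gamma$, and which varies at $r_c$, therefore stops the body. One with the sign of $\gamma$ sets it in motion. So the confinement of \cite[Corollary 5.2]{LM} cannot be improved to stability.
\end{remark*}

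\begin{remark*}
Gevrey regularity is the natural setting already for the Couette flow \cite{DM}. We do not reach the endpoint $\sigma=1/2$, which is attained for the problems in \cite{IJ1,IJ2}, and we consider only one body.
\end{remark*}

Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:dich} that of Theorem~\ref{thm:dich}. Three standard facts are collected in the Appendix.

Several ideas are borrowed. The nonlinear change of variables and the use of weights that favor resonant modes are due to \cite{BM}, and we use the polar coordinates of \cite{IJ1}. From \cite{J,IJ2} we take the Fourier bound on the Green function and the splitting off of the time integral of the nonlocal linear term. The Volterra approach is modeled on Landau damping \cite{MV}, and the instability argument is that of Grenier \cite{Gr}.

The proof has two new ingredients. The first is that we represent the body as one more Fourier mode, which is resonant at all times. Fluid and body then solve a single Volterra system, whose resolvent we bound pointwise. The second is an explicit replacement for the recursively defined weights of \cite{BM,IJ1}. At a frequency of size $n$ it is built on
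\[
g(t,n)=t\,n^{-1/2}\,\Theta(n/t),
\]
where $\Theta$ is periodic with square-root cusps at the integers. If $\tau$ is comparable to the distance from $t$ to the nearest resonant time $n/j$, then
\[
\partial_tg=\tau^{-1/2}+O(n^{1/2}/t).
\]
The first term absorbs the resonant interactions, and the second is paid for by a slowly decreasing Gevrey radius. Since $g$ is $\frac12$-H\"older in $n$, the product estimates are elementary. As a result, we need no estimate from the literature on inviscid damping.

\medskip
\noindent\textbf{Notations.} We write $X\lesssim Y$ for $X\le CY$. In Section~\ref{sec:main}, $C$ may depend on $a,m,\gamma,\bar\omega,r_1,r_2,\sigma,s,L$, but never on $\eps$, on time or on frequencies. A bar denotes the value of a quantity at the steady state. The exponent $N$ can be taken as large as we wish, and constants may depend on it. We often use that compactly supported $\Gev$ functions have Fourier transforms bounded by $Ce^{-|\xi|^\sigma/C}$.

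\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The solution is global and stays in $\Gev$ (Appendix~\ref{app:reg}), so only a priori estimates are needed. We shift time so that the initial time is $t=1$.

\subsection{Change of variables}

Fix $r_1'\in(a,r_1)$ and $r_2'>r_2$, and let
\[
V(t,r)=\frac1t\Big(\Omega(1,r)+\int_1^t\Omega(t',r)\,dt'\Big).
\]
We work on an interval $[1,T]$ on which
\begin{equation}\label{hyp}
\operatorname{supp}(\omega-\bar\omega)\subset\{r_1'\le r\le r_2'\}\qquad\text{and}\qquad\partial_rV<0 .
\end{equation}
Then $V=\Omega=\bar\Omega$ for $r\le r_1'$, and $V=\Omega=\Gamma/(2\pi r^2)$ for $r\ge r_2'$. Hence $V(t,\cdot)$ and $\bar\Omega$ map $(a,\infty)$ diffeomorphically onto the same interval. We use the coordinates
\[
v=V(t,r),\qquad z=\theta-tv,
\]
and we view $r$ as a function of $(t,v)$, with $\bar r=\bar\Omega^{-1}$. For functions of $(z,v)$, Fourier coefficients are taken in $z$. Set $b=\bar\omega\circ\bar r$ and
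\[
f=\omega-b,\qquad \alpha=r^{-1}\partial_r(r^2V)-b,\qquad Z=\Omega-V,\qquad Q=r^2Z .
\]
For small $\eps$ these four functions, and $b'$, are supported in $v\in I_0=[\bar\Omega(r_2')/2,\bar\Omega(r_1')]$. Fix $\chi\in\Gev$, compactly supported in the range of $\bar\Omega$ and equal to $1$ near $I_0$. Let
\[
S=-r\partial_rV=2v-b-\alpha=\bar S-\alpha,\qquad J=\frac{r^2}S,\qquad\beta=\frac\chi J,\qquad\phi=\chi\psi .
\]

With $\partial_L=\partial_v-t\partial_z$, the radial derivative at fixed $\theta$ is $r\partial_r=-S\partial_L$. Also $\partial_t(tV)=\Omega$ and $\partial_tV=Z/t$. A particle obeys $\dot\theta=\Omega+r^{-1}\partial_r\psi$ and $\dot r=-r^{-1}\partial_\theta\psi$. Near $I_0$ it therefore moves in the coordinates $(z,v)$ with velocity
\[
U=(U^z,U^v)=\big(-\beta\partial_v\phi,\ \beta\partial_z\phi+Z/t\big).
\]
At fixed $r$ we have $\partial_t(r^2\Omega)=\av{\omega\,\partial_\theta\psi}$ and $r^{-1}\partial_r(r^2\Omega)=\av\omega$. On radial functions, $\partial_t$ at fixed $r$ becomes $\partial_t+(Z/t)\partial_v$. We obtain
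\begin{align}
\partial_tf+U\cdot\nabla f&=-b'\beta\,\partial_z\phi-b'Z/t,\label{eq:f}\\
\partial_t\alpha+(Z/t)\partial_v\alpha&=(\av f-\alpha)/t-b'Z/t,\label{eq:alpha}\\
\partial_tQ+(Z/t)\partial_vQ+Q/t&=\av{f\,\partial_z\phi},\label{eq:Q}\\
\av f-\alpha&=-\beta\,\partial_vQ .\label{eq:rel}
\end{align}
At $t=1$ we have $Q=0$, $\alpha=\av f$ and $|\Gamma-\bar\Gamma|+|\zeta|\lesssim\eps$. Moreover $f(1)$ is $O(\eps)$ in a fixed $\Gev$ norm. To see this, differentiate along the segment from $\bar\omega$ to $\omega^\ini$, and use that $\Gev$ is stable under composition and inversion.

\subsection{The weights}

Let $\xi=(k,\eta)\in\Z\times\R$ be dual to $(z,v)$, and let $\delta=\min(s-\frac12,\frac14)$. Define
\begin{gather*}
n=\max(1,|k|,|\eta|),\qquad\Lambda=|k|+|\eta-kt|,\qquad d=\frac nt+\dist\big(n,\{t,2t,3t,\dots\}\big),\\
\mu=\frac{n^s}{t^{1+\delta}},\qquad q=\frac n{td},\qquad R=\mu+q,\qquad\nu=1+\frac n{t^2},\\
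\tilde B=\max\Big(1,\frac t{4d}\Big),\qquad B=\max\Big(1,\frac t{8\Lambda}\Big)\ \text{ if }k\ne0,\qquad B=1\ \text{ if }k=0 .
\end{gather*}
Expressions containing $\Lambda$ are used only for $k\ne0$.

A positive function $H$ is \emph{tempered} if $H(t,\xi)\lesssim n(\xi-\xi')^CH(t,\xi')$ for all $\xi,\xi'$. It is \emph{$\eta$-tempered} if this holds when $k=k'$. Since $d\ge1/2$ and $d$ is $2$-Lipschitz in $n$, the functions $n,d,\mu,q,R,\nu,\tilde B$ are tempered. The functions $\Lambda$ and $B$ are $\eta$-tempered.

\begin{lemma}
We have $1\le B\le\tilde B\lesssim n$, with $\tilde B=1$ if $n\ge t^2$ or $n\le 3t/4$. Furthermore,
\begin{gather}
|k|t\le n+\Lambda\le2n\Lambda,\qquad\Lambda\le3nt,\qquad B|k|\lesssim n,\label{w1}\\
\frac n{t\Lambda}\le2q,\qquad\frac{\nu|k|}{\Lambda^2}\lesssim q,\label{w2}\\
t^{-1-\delta}\le R\lesssim n^2t^{-1-\delta},\qquad n\,t^{\delta-2}\le\nu\mu,\label{w3}\\
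\tilde B\,t^{\delta-2}\lesssim R,\qquad\text{and}\qquad\tilde B/t\lesssim R\ \text{ if }n\ge t/2 .\label{w4}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{w1} follow from the definitions. For $k\neq0$ we have $|n-|k|t|\le|\eta-kt|$ and $n\le t\Lambda$, so $d\le2\Lambda$. This gives $B\le\tilde B$ and, with \eqref{w1}, it gives \eqref{w2}. From $t\le n+d\lesssim nd$ we get $\tilde B\lesssim n$ and $q\lesssim n^2/t^2$. Next, $n/\nu\le\min(n,t^2)\le n^st^{2-2s}$, which completes \eqref{w3} because $\delta\le s-1/2$.

If $\tilde B>1$, then $d<t/4$. This forces $3t/4<n<t^2$, and then $\tilde B/t=1/(4d)\le q$. If $\tilde B=1$, then \eqref{w4} follows from $R\ge\mu$.
\end{proof}

Let $\Theta$ be the continuous $1$-periodic function given by $\Theta(x)=2\sqrt2\,x-2\operatorname{sgn}(x)|x|^{1/2}$ for $|x|\le1/2$. It vanishes at integers and half-integers. Set
\begin{gather*}
g(t,n)=t\,n^{-1/2}\,\Theta(n/t)\,\mathbf 1_{n\ge t/2},\\
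\lambda(t)=1+K_2t^{-\delta},\qquad A(t,\xi)=\exp\big(\lambda(t)n^s-K_1g(t,n)\big).
\end{gather*}
When $\xi=\xi_1+\xi_2$, we write $n_j,k_j,\Lambda_j$ for the values at $\xi_j$.

\begin{lemma}\label{lem:A}
The constants $K_1,K_2>0$ can be chosen so that the following holds.
\begin{enumerate}
\item[(i)] For $W\in\{A,AB,A\tilde B,\nu AB\}$ we have $-\partial_t\log W\ge R$ for a.e. $t$.
\item[(ii)] We have $e^{n^s/2}\lesssim A\lesssim e^{Cn^s}$ and $A(\xi)\lesssim e^{Cn(\xi-\xi')^s}A(\xi')$.
\item[(iii)] If $\xi=\xi_1+\xi_2$ and $n_2\le n_1$, then
\begin{align}
A(\xi)&\lesssim n_2^{-N}A(\xi_1)A(\xi_2),\label{prodA}\\
n_1t^{\delta-2}|A(\xi)-A(\xi_1)|&\lesssim n_2^{-N}\mu(\xi_1)A(\xi_1)A(\xi_2).\label{commA}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
All the weights are locally absolutely continuous in $t$. For $n>t/2$ let $\tau=(t^2/n)\dist(n/t,\Z)$, so that $q=1/(1+\tau)$. Then
\[
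\partial_tg=n^{-1/2}\Theta(n/t)-\frac{n^{1/2}}t\Theta'(n/t)=\tau^{-1/2}+O\Big(\frac{n^{1/2}}t\Big)\ge q-C\mu,
\]
where we used $\delta\le s-1/2$. For $n<t/2$ we have $\partial_tg=0$ and $q\le2n/t^2\lesssim\mu$, so the same lower bound holds.

Where $B>1$ we have $|k|t\lesssim n$, hence $|\partial_t\log B|\le1/t+|k|/\Lambda\lesssim q$. Where $\tilde B>1$ we have $|\partial_td|\lesssim n/t$, hence $|\partial_t\log\tilde B|\lesssim q$. Also $\nu$ decreases in time. Therefore
\[
-\partial_t\log W\ge(K_1-C)q+(\delta K_2-CK_1)\mu .
\]
Choosing $K_1$ and then $K_2$ gives (i).

The function $\Theta$ is bounded and $\frac12$-H\"older, and $\Theta(1/2)=0$. Hence $|g|\lesssim n^{1/2}$ and
\begin{equation}\label{holder}
|g(t,n)-g(t,n')|\lesssim\Big(1+\frac{\min(n,n')}t\Big)^{-1/2}|n-n'|^{1/2}.
\end{equation}
As $s>1/2$, this gives (ii).

For (iii), let $E=\log A(\xi)-\log A(\xi_1)$. We have $|n-n_1|\le n_2$ and $(n_1+n_2)^s\le n_1^s+sn_2^s$. So $E\le s\lambda n_2^s+Cn_2^{1/2}$, while $\log A(\xi_2)\ge\lambda n_2^s-Cn_2^{1/2}$. Thus $\max(1,e^E)\lesssim n_2^{-N}A(\xi_2)$, which proves \eqref{prodA}. Finally, $n\ge n_1/(2n_2)$ and \eqref{holder} give
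\[
|E|\lesssim n_2^2\big(n_1^{s-1}+(t/n_1)^{1/2}\big).
\]
Since $\delta\le1/4$, we get $n_1t^{\delta-2}|E|\lesssim n_2^2\mu(\xi_1)$. Now \eqref{commA} follows from $|e^E-1|\le|E|\max(1,e^E)$.
\end{proof}

\subsection{Products and transport terms}

For a weight $W$ we define, on $[1,T]$,
\[
\|F\|_W=\|W\hat F\|_{L^\infty_tL^2_\xi}+\|R^{1/2}W\hat F\|_{L^2_{t,\xi}},\qquad\|F\|'_W=\|R^{-1/2}W\hat F\|_{L^2_{t,\xi}}\le\|F\|_{W/R}.
\]
We use the same notation for functions given directly on the Fourier side, and we also write $W$ for the Fourier multiplier. For scalar functions of time we set
\[
\tn\zeta=\|\mathfrak a\zeta\|_{L^\infty(1,T)}+\|\mathfrak a\zeta\|_{L^2(1,T)},\qquad\mathfrak a(t)=t\,e^{\lambda(t)t^s}.
\]
For the weights of Lemma~\ref{lem:A}(i), and with $(\cdot,\cdot)$ the $L^2$ product, we have the energy inequality
\begin{equation}\label{energy}
\frac12\|WF(t)\|_{L^2}^2+\int_1^t\|R^{1/2}WF\|_{L^2}^2\le\frac12\|WF(1)\|_{L^2}^2+\Re\int_1^t(WF,W\partial_tF).
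\end{equation}
It also holds for $W=t^{1-\delta}A$, with $\partial_tF$ replaced by $\partial_tF+F/t$.

All bilinear estimates below follow one scheme. We bound the symbol using \eqref{prodA}, which gains any power of the lower frequency. This gain lets us move tempered factors between $\xi$ and the higher frequency. We then apply Young's inequality $L^2*L^1\subset L^2$, using $n^{-2}\in L^2(\Z\times\R)$ and measuring the low-frequency factor in $L^\infty_t$.

\begin{lemma}\label{lem:prod}
Let $H$ be $\eta$-tempered, with $H_0(t)n^{-2}\lesssim H\lesssim H_0(t)\tilde B$ for some function $H_0$. If $\varrho$ depends only on $(t,v)$, then
\[
\|\varrho F\|_{HA}\lesssim\|\varrho\|_{A\tilde B}\|F\|_{HA}.
\]
This applies when $H$ is a power of $t$ times one of $1$, $1/n$, $B$, $\tilde B$, $B/R$, $1/\Lambda$, $\Lambda/n$, $B\Lambda/n$. A fixed compactly supported $\varrho(v)\in\Gev$ satisfies $\|\varrho\|_{A\tilde B}\lesssim1$.
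\end{lemma}

\begin{proof}
Let $\xi_1$ be the frequency of $F$ and $\xi_2=(0,\eta_2)$ that of $\varrho$. If $n_2\le n_1$, then $(HA)(\xi)\lesssim n_2^{-N}(HA)(\xi_1)A(\xi_2)$. If $n_1<n_2$, then
\[
(HA)(\xi)\lesssim n_1^{-N}H_0A(\xi_1)\,(A\tilde B)(\xi_2)\lesssim n_1^{2-N}(HA)(\xi_1)\,(A\tilde B)(\xi_2).
\]
This proves the estimate. The remaining assertions follow from \eqref{w1}, \eqref{w3} and $s<\sigma$.
\end{proof}

For a real vector field with $\av{U^z}=0$, set
\[
\|U\|=\|U^z\|_{t\Lambda A/n}+\|U^v-\av{U^v}\|_{t\Lambda AB/n}+\|\av{U^v}\|_{t^{2-\delta}A}.
\]

\begin{proposition}\label{prop:transport}
Let $F$ be real. Let $W=AB$, or let $U$ and $F$ be independent of $z$ and $W\in\{A\tilde B,t^{1-\delta}A\}$. Then
\begin{align}
\|U\cdot\nabla F\|'_W&\lesssim\|U\|\,\|F\|_{\nu W},\label{tr1}\\
\int_1^T\big|\big(WF,W(U\cdot\nabla F)\big)\big|\,dt&\lesssim\|U\|\,\|F\|_W^2 .\label{tr2}
\end{align}
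Moreover, for any $F$ and any $\phi$ with $\av\phi=0$,
\begin{equation}\label{flux}
\|\av{F\partial_z\phi}\|'_{t^{1-\delta}A}\lesssim\|F\|_A\|\phi\|_{t\Lambda A}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi_1$ be the frequency of $F$, $\xi_2$ that of $U$, and $\xi=\xi_1+\xi_2$. Let $\mathfrak u$ be the sum of the moduli of the three weighted Fourier transforms in $\|U\|$. By \eqref{w1},
\begin{equation}\label{Ulow}
A|\hat U|(\xi_2)\lesssim n_2^2\,t^{-2}\,\mathfrak u(\xi_2)\ \text{ if }k_2\ne0,\qquad A|\hat U|(\xi_2)\lesssim t^{\delta-2}\,\mathfrak u(\xi_2)\ \text{ if }k_2=0 .
\end{equation}
Estimate \eqref{tr1} follows from the claim
\begin{equation}\label{symbol}
W(\xi)\,|\hat U(\xi_2)\cdot\xi_1|\lesssim R(\xi)W(\xi_1)\mathfrak u(\xi_2)\times\begin{cases}n_2^{-N}\nu(\xi_1)&\text{if }n_2\le n_1,\\ n_1^{-N}&\text{if }n_1<n_2.\end{cases}
\end{equation}

Suppose first that $n_2\le n_1$. If $k_2=0$, then $W(\xi)\lesssim n_2^{-N}W(\xi_1)A(\xi_2)$, and we conclude by \eqref{Ulow} and \eqref{w3}. If $k_2\ne0$, then $W(\xi)\lesssim n_2^{-N}B(\xi)W(\xi_1)A(\xi_2)$. We conclude by \eqref{Ulow}, because \eqref{w2} and \eqref{w3} give
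\[
nt^{-2}B\lesssim nt^{-2}+q\lesssim\nu R .
\]

Suppose next that $n_1<n_2$, and use \eqref{prodA} with the indices exchanged. If $k_2=0$, the claim follows from \eqref{w4}. If $k_2\ne0$ and $k_1=0$, only $U^v$ contributes and $B(\xi)\lesssim n_1B(\xi_2)$, so the claim follows from $n_2/(t\Lambda_2)\le2q(\xi_2)$. If $k_1\neq 0$ and $k_2\ne0$, we must show that
\[
B(\xi)\frac{n_2}{t\Lambda_2}\lesssim n_1^Cq(\xi).
\]
This is \eqref{w2} when $B(\xi)=1$. Otherwise $k\ne0$, and we use that two different modes cannot be resonant together:
\[
t\le|k_1|t\le\Lambda+\Lambda_2+n_1\lesssim n_1(\Lambda+\Lambda_2).
\]
Hence
\[
B(\xi)\frac{n_2}{t\Lambda_2}\le\frac{n_2}{\Lambda\Lambda_2}\lesssim n_1\Big(\frac{n_2}{t\Lambda}+\frac{n_2}{t\Lambda_2}\Big)\lesssim n_1^Cq(\xi).
\]
This proves \eqref{symbol}.

We turn to \eqref{tr2}. Integration by parts and \eqref{Ulow} give $|(WF,U\cdot\nabla WF)|\lesssim t^{\delta-2}\|U\|\|WF\|_{L^2}^2$, and $t^{\delta-2}\le R$. It remains to bound the commutator, whose symbol is $(W(\xi)-W(\xi_1))\hat U(\xi_2)\cdot\xi_1$.

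In the region where $n_2\le n_1$ and $\min(n,n_1)\ge t^2$, we have $B=\tilde B=1$ at $\xi$ and $\xi_1$. There we use \eqref{commA} and \eqref{Ulow}. Outside this region $n_1\le t^2+n_2$, so $\nu(\xi_1)\lesssim n_2$, and we estimate the two terms separately. The term with $W(\xi)$ is bounded by \eqref{symbol}, where the factor $\nu(\xi_1)$ can now be dropped. For the term with $W(\xi_1)$, \eqref{Ulow} and \eqref{w3} give $n_1|\hat U(\xi_2)|\lesssim n_2^{-N}\mu(\xi_1)\mathfrak u(\xi_2)$. This proves \eqref{tr2}.

In \eqref{flux}, the factor to be bounded is $t^{1-\delta}|k|/(t\Lambda)$, evaluated at the frequency of $\phi$. If this is the higher frequency, we use $|k|/\Lambda\le 2q+1/t$, so the factor is $O(R)$. If it is the lower frequency, the factor is at most $2nt^{-1-\delta}$ by \eqref{w1}.
\end{proof}

\subsection{The stream function}

Define $\mathcal G$ by $\av{\mathcal GF}=0$ and
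\[
(\mathcal GF)_k(v)=\int\chi(v)\chi(v')\,G_k(\bar r(v),\bar r(v'))\,e^{ikt(v-v')}F_k(v')\,dv',\qquad k\ne0 .
\]
By Lemma~\ref{lem:green},
\begin{equation}\label{green}
|\widehat{\mathcal GF}(k,\eta)|\lesssim\Lambda^{-2}\int e^{-|\eta-\eta'|^\sigma/C}|\hat F(k,\eta')|\,d\eta' .
\end{equation}
By Lemma~\ref{lem:A}(ii) and $s<\sigma$, the convolution in \eqref{green} is bounded for $\|\cdot\|_{HA}$ whenever $H$ is $\eta$-tempered.

The body acts near the frequencies $\xi=\pm(1,t)$. At these points $tA=\mathfrak a$, $\Lambda=1$, and $R$, $\nu$, $B/t$ are comparable to $1$. Lemma~\ref{lem:A}(ii) therefore gives, for fixed compactly supported $\varrho\in\Gev$ and for $H\in\{t,t\Lambda,\nu B/R\}$,
\begin{equation}\label{trace}
\big\|\varrho(v)\,\ell(t)\,e^{\pm i(z+tv)}\big\|_{HA}\lesssim\tn\ell,\qquad \tn{\textstyle\int\varrho\,e^{\mp itv}F_{\pm1}\,dv}\lesssim\|F\|_{AB},
\end{equation}
where $\ell$ can be any scalar function.

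The linear parts of $\phi$ and $D$ are
\[
\phi^\lin=\mathcal G(\chi\bar Jf)+\chi\,p(\bar r)\Im\big(\ell^*e^{i(z+tv)}\big),\qquad D^\lin[f]=2\pi\int\chi\,p(\bar r)\bar J\,e^{itv}f_{-1}\,dv .
\]
With $b_1=-b'\bar\beta=(\bar\omega'/r)\circ\bar r$, we split $f=f^\sharp+f^\flat$, where
\begin{equation}\label{flat}
\partial_tf^\flat=b_1\partial_z\phi^\lin,\qquad f^\flat(1)=0 .
\end{equation}
Note that $\av{f^\flat}=0$. The quantity we shall control is
\[
\NN=\NN(T)=\eps+\|f^\sharp\|_{AB}+\|f^\flat\|_{\nu AB}+\|\alpha\|_{A\tilde B}+\|Q\|_{t^{1-\delta}A}+\tn\zeta+\tn\ell .
\]
The functions involved, as well as $\phi$, are compactly supported in $v$ and bounded in $\Gev$ on $[1,T]$. All our norms are therefore finite and continuous in $T$.

\begin{proposition}\label{prop:ell}
If $\NN$ is small enough, then
\[
\|\beta-\bar\beta\|_{A\tilde B}+\|\phi\|_{t\Lambda A}+\|U\|\lesssim\NN,\qquad\|Z\|_{t^{1-\delta}A}\lesssim\|Q\|_{t^{1-\delta}A},\qquad\|\phi-\phi^\lin\|_{t\Lambda A}\lesssim\NN^2,
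\]
and
\begin{equation}\label{ode}
M\ell=i\big(\bar\Gamma\zeta+D^\lin[f]\big)+\mathcal E,\qquad\tn{\mathcal E}\lesssim\NN^2 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:prod}, functions of $(t,v)$ form a Banach algebra for $\|\cdot\|_{A\tilde B}$. The function
\[
\alpha_1:=1/S-1/\bar S=\sum_{j\ge1}\alpha^j(\chi/\bar S)^{j+1}
\]
thus has norm $O(\NN)$. We have $\partial_v\log r=-1/S$, and $r=\bar r$ to the right of $I_0$. Hence on the support of $\chi$,
\[
\log(r/\bar r)=\int_v^{v+C}\alpha_1\,dv'
\]
for a fixed large $C$. The right side is a bounded Fourier multiplier applied to $\alpha_1$, so it has norm $O(\NN)$.

Call \emph{coefficient} any finite sum of terms $\varrho_0\,r^jS^{j'}$, where $j,j'\in\Z$ and $\varrho_0(v)\in\Gev$ is fixed and supported in $\operatorname{supp}\chi$. Expanding in power series, we see that every coefficient $\varrho$ satisfies
\begin{equation}\label{coef}
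\|\varrho\|_{A\tilde B}\lesssim1,\qquad\|\varrho-\bar\varrho\|_{A\tilde B}\lesssim\NN .
\end{equation}
This gives the bounds on $\beta$ and on $Z=\chi r^{-2}Q$. Since $D[\omega]=2\pi\int\chi p(r)Je^{itv}f_{-1}dv$, it also gives \eqref{ode}, by \eqref{impulse}, \eqref{trace} and $|\Gamma-\bar\Gamma|\lesssim\eps$.

Write $\phi=\phi^\omega+\phi^\ell$ according to the two terms of $\psi$ in \eqref{BS}. The norm $\|F\|_{t\Lambda A}$ is comparable to $\|\partial_zF\|_{tA}+\|\partial_LF\|_{tA}$. The operator $\partial_L$ annihilates $e^{\pm i(z+tv)}$, and both $\chi p(r)$ and $\partial_v(\chi p(r))$ are coefficients. By \eqref{trace}, \eqref{coef} and Lemma~\ref{lem:prod}, $\phi^\ell$ is $O(\NN)$ in $\|\cdot\|_{t\Lambda A}$ and differs from its linear part by $O(\NN^2)$.

As a function of $v$, the integral $\psi_k^\omega=\int G_k\omega_k\,r'dr'$ solves $\partial_v(S\partial_v\psi^\omega_k)-k^2\psi^\omega_k/S=J\omega_k$, and it tends to zero at both ends of the interval. The Green function of $\partial_v\bar S\partial_v-k^2/\bar S$ is $G_k(\bar r(v),\bar r(v'))$. Since $\omega_k=e^{-iktv}f_k$, and $\chi=1$ near the support of $\alpha$, we get
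\[
\phi^\omega=\mathcal G\big[\chi Jf+\partial_L(\alpha\,\partial_L\phi^\omega)-\partial_z(\alpha_1\partial_z\phi^\omega)\big].
\]
By \eqref{green}, $\|\mathcal GF\|_{t\Lambda A}\lesssim\|F\|_{tA/\Lambda}$, and $t/\Lambda\le8B$. Lemma~\ref{lem:prod} then yields
\[
\|\mathcal G(\chi\bar Jf)\|_{t\Lambda A}\lesssim\NN,\qquad\|\phi^\omega-\mathcal G(\chi\bar Jf)\|_{t\Lambda A}\lesssim\NN^2+\NN\|\phi^\omega\|_{t\Lambda A}.
\]
Absorbing the last term proves both bounds on $\phi$. The bound on $U$ follows from Lemma~\ref{lem:prod}, $|\eta|\le n$ and $B|k|\lesssim n$.
\end{proof}

\subsection{The coupled linear system}

We first prove an abstract resolvent bound. For $k\ge1$, consider operators acting on $\C^2$-valued functions of $(t,\eta)\in\R^2$ by
\[
(\mathcal K_kY)(t,\eta)=\int_{-\infty}^t\int_\R\mathcal K_k(t,\eta;t',\eta')\,Y(t',\eta')\,d\eta'dt' .
\]
We assume that they commute with the translations $(t,\eta)\mapsto(t+t_0,\eta+kt_0)$ and that, uniformly in $k$,
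\begin{equation}\label{kernel}
|\mathcal K_k(t,\eta;t',\eta')|\lesssim\frac k{\Lambda(t,k,\eta)^2}\,e^{-|\eta-\eta'|^\sigma/C}.
\end{equation}

\begin{lemma}\label{lem:volterra}
Assume that, for all $k\geq1$ and $\Im c\ge0$, the equation $Y=\mathcal K_kY$ has no nonzero solution of the form
\begin{equation}\label{mode}
Y=e^{-ikct}\,Y_0(\eta-kt),\qquad(1+|\cdot|)Y_0\in L^2(\R).
\end{equation}
Then there are operators $\mathcal R_k$ of the same form, satisfying \eqref{kernel} with other constants, with the following property. If $Y$ and $Y^0$ are bounded, supported in $1\le t\le T$ and rapidly decreasing in $\eta$, and if $Y=Y^0+\mathcal K_kY$ for $t\le T$, then $Y=Y^0+\mathcal R_kY^0$ for $t\le T$.
\end{lemma}

\begin{proof}
Use the variables $\eta$ and $\tau=t-\eta/k$, and let $\mathcal H=L^2((1+\tau^2)d\tau;\C^2)\subset L^1$. Then $\mathcal K_k$ is a convolution in $\eta$ with an operator-valued function $\mathcal K(x)$. The kernel of $\mathcal K(x)$ in $(\tau,\tau')$ is bounded by
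\begin{equation}\label{kernel2}
Ck^{-1}(1+\tau^2)^{-1}e^{-|x|^\sigma/C}.
\end{equation}
So $\mathcal K(x)$ is Hilbert--Schmidt on $\mathcal H$, with norm $O(k^{-1}e^{-|x|^\sigma/C})$. For $\vartheta\ge0$, let $\mathcal K^\vartheta$ be obtained by multiplying the kernel by $e^{-\vartheta(t-t')}$. It obeys the same bounds.

\emph{Invertibility.} The symbol $\hat{\mathcal K}^\vartheta(v)=\int\mathcal K^\vartheta(x)e^{ivx}dx$ is compact and continuous in $v\in\R$, and it tends to zero at infinity. A nonzero fixed vector would give a solution \eqref{mode} with $c=v+i\vartheta/k$. By the Fredholm alternative, $(1-\hat{\mathcal K}^\vartheta(v))^{-1}$ exists and is bounded in $v$. Hence $1-\mathcal K^\vartheta$ is invertible on $L^2(\R;\mathcal H)$.

\emph{Causality.} Call an operator causal if, for each $t_0$, its output for $t\le t_0$ depends only on its input for $t\le t_0$. Such operators form a closed algebra. The map $\vartheta\mapsto\mathcal K^\vartheta$ is norm continuous and tends to zero as $\vartheta\to\infty$. The set of $\vartheta$ for which $(1-\mathcal K^\vartheta)^{-1}$ is causal is closed. By Neumann series it is also open and contains all large $\vartheta$. So it contains $0$. Thus $\mathcal R=(1-\mathcal K)^{-1}-1$ is causal, which gives the formula for $Y$.

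\emph{Kernel bound.} In Hilbert--Schmidt norm, $\|\partial_v^j\hat{\mathcal K}\|_{L^2\cap L^\infty}\le C^{j+1}j!^{1/\sigma}$. By Leibniz' rule and induction, $(1-\hat{\mathcal K})^{-1}$ satisfies such bounds in $L^\infty$ for the operator norm. Hence $\hat{\mathcal R}=\hat{\mathcal K}(1-\hat{\mathcal K})^{-1}$ satisfies them in $L^2$ for the Hilbert--Schmidt norm. Plancherel's theorem gives, for some $C$,
\[
\int e^{|x|^\sigma/C}\|\mathcal R(x)\|_{\mathcal H\to\mathcal H}\,dx\le C .
\]
For large $k$ this bound also follows from the Neumann series, so it is uniform in $k$. Finally write $\mathcal R=\mathcal K+\mathcal K(1+\mathcal R)\mathcal K$. By \eqref{kernel2}, the columns of the right factor are bounded in $\mathcal H$. The rows of the left factor are functionals on $\mathcal H$ of norm $O(k^{-1}(1+\tau^2)^{-1})$. Both decay like $e^{-|x|^\sigma/C}$, and $|x|^\sigma$ is subadditive. Hence $\mathcal R$ satisfies \eqref{kernel2}, which is \eqref{kernel}.
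\end{proof}

\begin{proposition}\label{prop:lin}
If $\NN$ is small enough, then
\[
\|f^\flat\|_{\nu AB}+\tn\zeta+\tn\ell\lesssim\eps+\|f^\sharp\|_{AB}+\NN^2 .
\]
\end{proposition}

\begin{proof}
Since $f^\flat$ is real, it suffices to consider $k\ge1$. Let $e_0(x)=\pi^{-1/4}e^{-x^2/2}$. For $1\le t\le T$, define $Y=(Y^1,Y^2)$ by
\[
Y^1=\partial_t\hat f^\flat(t,k,\eta),\qquad Y^2=\mathbf 1_{k=1}\,\big(M\ell^*+\zeta^*\big)(t)\,e_0(\eta-t),
\]
and extend it by zero. Since $\ell=\dot\zeta$ and $\int e_0^2=1$, we have
\begin{equation}\label{recover}
\begin{aligned}
\hat f^\flat(t)&=\int_{-\infty}^tY^1\,dt',\\
\zeta^*(t)&=e^{-(t-1)/M}\zeta^*(1)+\frac1M\int_{-\infty}^t\int_\R e^{-(t-t')/M}e_0(\eta'-t')\,Y^2(t',\eta')\,d\eta'dt' .
\end{aligned}
\end{equation}
Equations \eqref{flat} and \eqref{ode} read
\begin{equation}\label{linsys}
\begin{aligned}
\partial_tf_k^\flat&=ikb_1\Big[\big(\mathcal G(\chi\bar Jf)\big)_k-\frac i2\mathbf 1_{k=1}\,p(\bar r)\,\ell^*e^{itv}\Big],\\
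M\ell^*&=-i\bar\Gamma\zeta^*-2\pi i\int\chi\,p(\bar r)\bar Je^{-itv}f_1\,dv+\mathcal E^* .
\end{aligned}
\end{equation}
Substitute \eqref{linsys} and then \eqref{recover} in the definition of $Y$. We obtain $Y=Y^0+\mathcal K_kY$ for $t\le T$, where $Y^0$ collects the terms containing $f^\sharp$, $\mathcal E$ and $\zeta(1)$.

The kernel of $\mathcal K_k$ depends only on $\eta-kt$, $\eta'-kt'$ and $t-t'$. Its part containing $\mathcal G$ satisfies \eqref{kernel} by \eqref{green}. The other parts occur only for $k=1$. They are bounded by
\[
Ce^{-|\eta-t|^\sigma/C}\Big(e^{-|\eta'-t|^\sigma/C}+e^{-(t-t')/M}e_0(\eta'-t')\Big),
\]
which also implies \eqref{kernel}.

We check the hypothesis of Lemma~\ref{lem:volterra}. Let $Y=\mathcal K_kY$ be of the form \eqref{mode}. Then $Y^1$ is the Fourier transform of $e^{ikt(v-c)}F(v)$ for some $F\in H^1$. The time integrals in \eqref{recover} correspond to
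\[
f_k^\flat=e^{ikt(v-c)}\frac{F}{ik(v-c-i0)},\qquad\zeta^*=\zeta_0e^{-ict}.
\]
For real $c$, the first formula is the limit from $\Im c>0$, by dominated convergence on the Fourier side, since $\hat F\in L^1$. Define $\ell^*$ by \eqref{linsys} with $f=f^\flat$ and $\mathcal E=0$. The equation for $Y^2$ says that $\ell^*=-ic\,\zeta_0e^{-ict}$. The equation for $Y^1$ says that $F=ikb_1\psi$, where
\[
\psi(r)=\int G_k(r,\bar r(v'))\frac{\bar JF}{ik(v'-c-i0)}\,dv'-\frac c2\zeta_0\,p(r).
\]
By \eqref{green}, $\psi\in H^1_{\rm loc}$. As $b_1\bar J\,|dv|=\bar\omega'\,dr$, the pair $(\psi,\zeta_0)$ solves \eqref{rayleigh}. Spectral stability gives $Y=0$. Thus Lemma~\ref{lem:volterra} applies.

By \eqref{green}, \eqref{trace} and the bound $\nu k/\Lambda^2\lesssim R$ from \eqref{w2},
\[
\|Y^0\|'_{\nu AB}\lesssim\|f^\sharp\|_{AB}+\tn{\mathcal E}+\eps .
\]
The same bound, with \eqref{kernel} and then \eqref{energy}, gives
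\[
\|\mathcal RY^0\|'_{\nu AB}\lesssim\Big\|\int_1^t|Y^0|\,dt'\Big\|_{AB}\lesssim\|Y^0\|'_{AB}.
\]
Hence $\|Y\|'_{\nu AB}\lesssim\eps+\|f^\sharp\|_{AB}+\NN^2$. By \eqref{energy} this controls $\|f^\flat\|_{\nu AB}$. It also controls $\|\mathfrak a(M\dot\zeta+\zeta)\|_{L^2}$. Since $\mathfrak a(t)\lesssim e^{C(t-t')^s}\mathfrak a(t')$ for $t'\le t$, Young's inequality in \eqref{recover} gives the bound on $\tn\zeta$. The bound on $\tn\ell$ follows from \eqref{ode} and \eqref{trace}.
\end{proof}

\subsection{End of the proof}

\textbf{Step 1: energy estimates.} Assume that $\NN$ is small. We apply \eqref{energy} and \eqref{tr2} to $Q$, $f^\sharp$ and $\alpha$, in this order. Each linear forcing term then involves only quantities that have already been estimated.

By \eqref{eq:Q}, \eqref{flux} and Proposition~\ref{prop:ell},
\begin{equation}\label{estQ}
\|Q\|_{t^{1-\delta}A}\lesssim\NN^{3/2}.
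\end{equation}
By \eqref{w4} and Lemma~\ref{lem:prod}, it follows that $\|b'Z/t\|'_{A\tilde B}\lesssim\NN^{3/2}$.

Next, \eqref{eq:f} and \eqref{flat} give
\[
\partial_tf^\sharp+U\cdot\nabla f^\sharp=-U\cdot\nabla f^\flat-b'(\beta-\bar\beta)\partial_z\phi+b_1\partial_z(\phi-\phi^\lin)-b'Z/t .
\]
The first term on the right is $O(\NN^2)$ in $\|\cdot\|'_{AB}$, by \eqref{tr1}. By \eqref{w1} and \eqref{w2}, $\|\partial_zF\|_{AB/R}\lesssim\|F\|_{t\Lambda A}$. So Lemma~\ref{lem:prod} and Proposition~\ref{prop:ell} give the same bound for the next two terms. Therefore
\begin{equation}\label{estf}
\|f^\sharp\|_{AB}\lesssim\eps+\NN^{3/2}.
\end{equation}

In \eqref{eq:alpha} it remains to treat $(\av f-\alpha)/t$. At frequencies $n\ge t/2$, the term $-\alpha/t$ contributes with a good sign. The term $\av f/t=\av{f^\sharp}/t$ is bounded there in $\|\cdot\|'_{A\tilde B}$ by $C\|f^\sharp\|_A$, thanks to \eqref{w4}. At frequencies $n<t/2$ we have $\tilde B=1$ and $nt^{\delta-2}\lesssim R$. There \eqref{eq:rel} bounds the whole term in $\|\cdot\|'_{A\tilde B}$ by
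\[
C\|\beta\partial_vQ\|_{t^{1-\delta}A/n}\lesssim\|Q\|_{t^{1-\delta}A}.
\]
Hence $\|\alpha\|_{A\tilde B}\lesssim\eps+\NN^{3/2}$. With \eqref{estQ}, \eqref{estf} and Proposition~\ref{prop:lin}, we have proved
\begin{equation}\label{closed}
\NN\lesssim\eps+\NN^{3/2}.
\end{equation}

\medskip
\noindent\textbf{Step 2: continuation.} The function $\NN(T)$ is continuous and $\NN(1)\lesssim\eps$. For small $\eps_0$, \eqref{closed} therefore gives $\NN(T)\lesssim\eps$ as long as \eqref{hyp} holds. Proposition~\ref{prop:ell} and \eqref{w1} then yield
\begin{equation}\label{decay}
\|f\|_{L^\infty}+\|\alpha\|_{L^\infty}+t\|\partial_L\phi\|_{L^\infty}+t^2\|\partial_z\phi\|_{L^\infty}\lesssim\eps .
\end{equation}
In particular $S\ge\bar S/2$, and the radial velocity in $\{r_1'\le r\le r_2'\}$ is $O(\eps t^{-2})$. The support of $\nabla\omega$ is transported, so $\omega-\bar\omega$ stays supported in $\{r_1-C\eps\le r\le r_2+C\eps\}$. Both conditions in \eqref{hyp} thus hold with a margin. By continuity they hold for all time, and $\NN(T)\lesssim\eps$ for every $T$.

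\medskip
\noindent\textbf{Step 3: asymptotics.} Since $\mathfrak a(t)\ge e^{t^s}$, we obtain \eqref{stop}. At fixed $r$, the function $\partial_t(r^2\Omega)=\av{f\partial_z\phi}$ is $O(\eps^2t^{-2})$ and is supported in $[r_1',r_2']$. Hence $\Omega$ has a limit $\Omega_\infty$, and $r|\Omega-\Omega_\infty|\lesssim\eps^2/t$.

The terms of $u$ that contain $\ell$ are $O(|\ell|)$. It remains to bound $\nabla\psi^\omega$, where $\psi^\omega$ is the sum in \eqref{BS}. On the annulus $r_1'\le r\le r_2'$ this gradient is $O(\eps/t)$, by \eqref{decay}. Outside the annulus $\psi^\omega$ is harmonic, and its gradient vanishes at infinity. It is harmonic across the origin if $a=0$, and it extends by odd reflection across $r=a$ if $a>0$. The maximum principle gives $|\nabla\psi^\omega|\lesssim\eps/t$ everywhere. This proves \eqref{damp}. The weak convergence of the bounded function $\omega$ follows by taking the curl. \qed

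\section{Proof of Theorem~\ref{thm:dich}}\label{sec:dich}

We have $r\bar\Omega'=\bar\omega-2\bar\Omega=-(\gamma+O(\kappa))/(\pi r^2)$, so $\bar\omega=\kappa w$ is a profile for small $\kappa$. The cutoff $\chi$ and the constants in Lemma~\ref{lem:green} can be chosen independently of small $\kappa$.

\medskip
\noindent\textbf{Step 1: the dispersion relation.} Let $\|F\|_{\mathcal W}=\|\hat F\|_{L^1}$, computed in the variable $v=\bar\Omega(r)$. For $\Im c\ge0$,
\[
\frac1{v-c-i0}=i\int_0^\infty e^{-it(v-c)}dt,
\]
so the Fourier transform of $F/(v-c-i0)$ is bounded by $\|F\|_{\mathcal W}$. Lemma~\ref{lem:green} gives, uniformly in $k$ and $c$,
\[
\|\chi\mathcal T_{k,c}\psi\|_{\mathcal W}+\Big|\int\frac{p\,\bar\omega'\psi}{\bar\Omega-c-i0}\,dr\Big|\lesssim\kappa\|\chi\psi\|_{\mathcal W}.
\]
Thus $1-\mathcal T_{k,c}$ is invertible, and \eqref{rayleigh} has only the zero solution for $k\ge2$. For $k=1$, a nonzero solution has $\zeta_0\ne0$, and it exists exactly when $c$ is a zero of
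\[
\Delta(c)=Mc-\bar\Gamma+\pi c\int\frac{p\,\bar\omega'\,(1-\mathcal T_{1,c})^{-1}p}{\bar\Omega-c-i0}\,dr .
\]
This function is holomorphic for $\Im c>0$, and
\[
\Delta(c)=Mc-\bar\Gamma+\pi\kappa cE_\kappa(c)+O(\kappa^2|c|),\qquad E_\kappa(c)=\int\frac{p^2w'}{\bar\Omega-c-i0}\,dr .
\]
In the variable $v$, $E_\kappa$ is the Cauchy integral of a smooth compactly supported density that depends smoothly on $\kappa$. So it is bounded and Lipschitz in $(\kappa,c)$. Every zero with $\Im c\ge0$ therefore satisfies $c=c_0+O(\kappa)$, where $c_0=\gamma/M$. For such $c$,
\[
\Delta(c)=M(c-c_1)+O(\kappa^2),\qquad c_1=\frac{\bar\Gamma-\pi\kappa c_0E_0(c_0)}M .
\]
The function $\gamma/(2\pi r^2)$ equals $c_0$ at $r_c$, with derivative $-2c_0/r_c$. Plemelj's formula and $M=2\pi r_c^2$ give
\begin{equation}\label{rate}
\Im c_1=-\kappa\,\frac{\pi\,p(r_c)^2}{4r_c}\,w'(r_c).
\end{equation}
Here $p(r_c)>0$, because $m>\pi a^2$.

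If $w'(r_c)>0$, then $|c-c_1|\gtrsim\kappa$ whenever $\Im c\ge0$. So $\Delta$ has no zero there, which proves (i).

If $w'(r_c)<0$, Rouch\'e's theorem on the circle $|c-c_1|=\frac12\Im c_1$ gives a zero $c$ with $\vartheta:=\Im c>0$. All zeros are $c_1+O(\kappa^2)$, so none has imaginary part at least $2\vartheta$.

\medskip
\noindent\textbf{Step 2: nonlinear instability.} Assume $w'(r_c)<0$ and fix $\kappa$. We consider solutions with $\Gamma=\bar\Gamma$. By \eqref{BS} and \eqref{impulse}, the pair $X=(\omega-\bar\omega,\zeta)$ solves
\[
\dot X=\mathcal LX+\mathcal B(X,X).
\]
Here $\mathcal L$ is the linearized operator, and $\mathcal B(X,\tilde X)=(-u[X]\cdot\nabla\tilde\omega,0)$ for $\tilde X=(\tilde\omega,\tilde\zeta)$. The field $u[X]$ is the perturbation of $u-\ell$, which is linear in $X$.

Consider a forcing $(\Re(e^{\varsigma t+ik\theta}F(r)),0)$, where $k\ge0$, $\Re\varsigma\ge2\vartheta$, and $F\in\Gev$ is supported in $[r_1,r_2]$. The forced linear equation has a solution whose vorticity is of the same form, and with $\zeta^*$ a multiple of $e^{\varsigma t}$. For $k=0$ one divides by $\varsigma$. For $k\ge1$, Step 1 allows us to solve the inhomogeneous version of \eqref{rayleigh} at $c'=i\varsigma/k$. The vorticity amplitude is then
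\[
\frac{\bar\omega'\psi/r+F/(ik)}{\bar\Omega-c'}.
\]
It belongs to $\Gev$, because $\psi$ solves a linear ordinary differential equation with $\Gev$ coefficients.

Let $X_1$ be the real growing mode associated with $c$. By the preceding paragraph we can solve, inductively,
\[
\dot X_j=\mathcal LX_j+\sum_{j'+j''=j}\mathcal B(X_{j'},X_{j''}),\qquad2\le j\le N,
\]
with $X_j=O(e^{j\vartheta t})$ in a $\Gev$ norm for $t\le0$. The vorticities have zero integral and are supported in $\{r_1\le r\le r_2\}$. The sum $X^{\rm app}=\sum_{j\le N}X_j$ solves the nonlinear equation up to $O(e^{(N+1)\vartheta t})$.

Let $X$ be the exact solution with $X(-T)=X^{\rm app}(-T)$. Set $\tilde X=X-X^{\rm app}=(\tilde\omega,\tilde\zeta)$ and $\|\tilde X\|=\|\tilde\omega\|_{L^2}+|\tilde\zeta|$. The function $\tilde\omega$ is transported by the divergence-free field $u-\ell$. Its source is $-u[\tilde X]\cdot\nabla\omega^{\rm app}$ plus the residual, where $\omega^{\rm app}$ includes $\bar\omega$. As long as $t\le0$ and $\omega-\bar\omega$ is supported in $\{r_1'\le r\le r_2'\}$, we get
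\[
\frac d{dt}\|\tilde X\|\le(C_0+C_Ne^{\vartheta t})\|\tilde X\|+C_Ne^{(N+1)\vartheta t},
\]
with $C_0$ independent of $N$. Fix $N\geq1$ with $(N+1)\vartheta>C_0$. Then $\|\tilde X\|\lesssim e^{(N+1)\vartheta t}$, uniformly in $T$.

The radial velocity on the annulus is bounded by
\[
C\big(\|\omega-\bar\omega\|_{L^2}^{1/2}\|\omega-\bar\omega\|_{L^\infty}^{1/2}+|\ell|\big)\lesssim e^{\vartheta t/2}.
\]
So the support condition persists until a time $-t_1$, with $t_1$ large and independent of $T$. Enlarging $t_1$ if necessary, we find
\[
|\ell(-t_1)|\ge|c\,\zeta_0|\,e^{-\vartheta t_1}-Ce^{-2\vartheta t_1}=:\eps_1>0 .
\]
The data at time $-T$ satisfy \eqref{data} with a fixed $L$ and with $\eps=Ce^{-\vartheta T}$. Letting $T\to\infty$ proves (ii). \qed

\appendix
\section{Some standard facts}

\subsection{The impulse}\label{app:impulse}

Let $a=0$. Since $K$ is odd, $\frac d{dt}\int x\,\omega\,dx=-\gamma(K*\omega)(h)$. Hence $m\dot h-i(\gamma h+\int x\,\omega\,dx)$ is constant, which is \eqref{impulse}.

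Let $a>0$. Extend $u$ by $\dot h$ inside the disc. The extension solves the Euler equations in the plane, with a force supported on the disc whose integral is $(\pi a^2-m)\ddot h$. The first moment of the vorticity equation gives
\[
(m-\pi a^2)\ddot h=i\frac d{dt}\int x\operatorname{curl}u .
\]
The curl consists of $\omega$ and a sheet on $r=a$ of strength $a\Omega+\partial_r\psi$. Using \eqref{BS}, $\partial_rG_1(a,r')=-1/r'$ and $p'(a)=2$, we find
\[
\int x\operatorname{curl}u=\Gamma h+D[\omega]+2\pi ia^2\ell .
\]
Thus $M\ell-i(\Gamma h+D[\omega])$ is constant, which is again \eqref{impulse}.

\subsection{Persistence of regularity}\label{app:reg}

For our data there is a unique global solution with bounded vorticity. On bounded time intervals this vorticity has bounded support and is constant near the body. For $a=0$ this is \cite[Theorems 1.2, 1.4 and 1.5]{LM}. For $a>0$, existence and uniqueness are in \cite{GS} (see also \cite[Theorem 1.9]{Su}). The two properties of $\omega$ then hold because the flow is a log-Lipschitz flow preserving the boundary.

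Extend $\omega$ to $r\le a$ by its constant value. For $r>a$, the stream function of $u-\ell$ differs from the Newtonian potential of $\omega$ by a harmonic function. Multiply it by a $\Gev$ cutoff equal to $1$ near the support of $\nabla\omega$. Then $\omega$ is transported by a compactly supported divergence-free field $\tilde u$, and it stays smooth by the classical argument for the Euler equations.

Let $|F|_\rho=\|(1+|\xi|)^5e^{\rho(1+|\xi|)^\sigma}\hat F\|_{L^2}$. For small $\rho\geq0$ we have $|\nabla\tilde u|_\rho\lesssim1+|\omega|_\rho$. The Gevrey energy estimate of \cite{LO,KV} uses only this bound and incompressibility. It gives
\[
\frac d{dt}|\omega|_\rho^2\le C(1+|\omega|_\rho^2)+\big(2\dot\rho+C\rho(1+|\omega|_\rho)\big)\big|(1+|\nabla|)^{\sigma/2}\omega\big|_\rho^2,
\]
where $C$ depends on the time interval and on Sobolev norms. Choosing $2\dot\rho=-C\rho(1+|\omega|_\rho)$ keeps $\rho$ positive and $|\omega|_\rho$ finite. So $\omega$ is bounded in $\Gev$ on bounded time intervals.

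\subsection{The Green function}

The following bound is of the type used in \cite{J,IJ2}.

\begin{lemma}\label{lem:green}
Uniformly in $k\ne0$,
\[
\Big|\iint\chi(v)\chi(v')G_k(\bar r(v),\bar r(v'))\,e^{-i\eta v+i\eta'v'}dv\,dv'\Big|\lesssim\frac{e^{-|\eta-\eta'|^\sigma/C}}{k^2+\eta^2}.
\]
\end{lemma}

\begin{proof}
Set $v'=v+x$ and $H(v,x)=\chi(v)\chi(v')G_k(\bar r(v),\bar r(v'))$. The first power in $G_k$ is $e^{-|k||x|\varrho_1(v,x)}$. The second one, present only if $a>0$, is $e^{-|k|\varrho_2(v,x)}$. On the support of $H$, the functions $\varrho_1,\varrho_2$ are in $\Gev$ and bounded below by a positive constant.

For $X\ge0$, Cauchy's estimates for $\varrho\mapsto e^{-X\varrho}$ on a half-plane $\Re\varrho>1/C$ are uniform in $X$ and retain a factor $e^{-X/C}$. Composition therefore gives
\[
|\partial_v^j\partial_x^{j'}H|\le C^{j+1}j!^{1/\sigma}\,|k|^{j'-1}e^{-|k||x|/C},\qquad j\ge0,\quad j'\le2,\quad x\ne0 .
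\]
The integral in $v$ yields the factor $e^{-|\eta-\eta'|^\sigma/C}$. The integral in $x$ is then $O(k^{-2})$. It is also $O(\eta'^{-2})$, by two integrations by parts, because $H$ is continuous at $x=0$ and $\partial_xH$ has a bounded jump. Enlarging $C$ lets us replace $\eta'$ by $\eta$ in the denominator.
\end{proof}

\end{document}
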